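# Tight Work Bounds for Exact DBSCAN in Four and Five Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best published algorithms for exact Euclidean DBSCAN take about $n^{4/3}$ work in four dimensions and $n^{3/2}$ work in five. Both exponents come from a 1991 algorithm for bichromatic closest pairs. This paper shows that, for integer coordinates of polynomial size, the right exponent in both dimensions is $4/3$, unless Hopcroft's point–line incidence problem has a polynomially faster algorithm. We give a deterministic algorithm for five-dimensional DBSCAN with $O(n^{4/3+\delta})$ work for every $\delta>0$ and $O(\log^2 n)$ depth. The same work bound holds for bichromatic closest pair, diameter and Euclidean minimum spanning tree in five dimensions, and for offline halfspace emptiness in six. We also reduce Hopcroft's problem to DBSCAN in four dimensions. The previous reduction needed five.

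## 1 Introduction

DBSCAN [13] clusters a point set by linking nearby points in dense regions. In constant dimension $d$, its expensive step is deciding whether two groups of points contain a pair within distance $\epsilon$. This is the decision version of the bichromatic closest pair (BCP) problem, which also governs the cost of the Euclidean minimum spanning tree (EMST).

In the plane, DBSCAN takes $O(n\log n)$ work [5]. For $d\ge3$, the published bounds have exponent $2-2/(\lceil d/2\rceil+1)$. Agarwal et al. [1] obtained this exponent for BCP and EMST, and Gan and Tao [14] carried it over to DBSCAN. Wang, Gu and Shun [22] matched it with polylogarithmic depth. Chan and Zheng [7] removed the remaining lower-order factors for BCP and EMST.

The known evidence of hardness is a reduction from Hopcroft's problem, for which the best known exponent is $4/3$. That reduction works for $d\ge5$ [11, 14]. So the upper and lower bounds did not meet. In four dimensions there was an algorithm with exponent $4/3$ but no hardness result. In five dimensions there was hardness at $4/3$, but the algorithm had exponent $3/2$.

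This paper closes both gaps. The algorithm itself is short. It applies a linear change of coordinates, rounds to a grid of constant size, and recurses on a cheap cover of the undecided pairs. The difficulty is to prove that a cheap cover always exists. If it did not, a limiting argument would produce a measure on the contacts between points and supporting hyperplanes that is too spread out. We rule out such a measure using convexity and projective geometry.

The contributions are as follows.

1. A deterministic algorithm for exact DBSCAN in five dimensions with $O(n^{4/3+\delta}U^\delta+n\cdot\mathsf{minPts})$ work and polylogarithmic depth, for integer coordinates bounded by $U$.
2. The same exponent for BCP, diameter and EMST in five dimensions, and for offline halfspace emptiness in six. The previous exponent was $3/2$ in each case.
3. A reduction from Hopcroft's problem to DBSCAN, BCP and EMST in four dimensions.

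The algorithm does not cover arbitrary real inputs, and the lower bound is conditional. The constants come from a compactness argument, so we make no claim of practicality.

## 2 Preliminaries

**DBSCAN Definition.** The input is a set of $n$ points and parameters $\epsilon$ and $\mathsf{minPts}$. A point is a *core point* if at least $\mathsf{minPts}$ input points lie within distance $\epsilon$ of it. Join two core points if their distance is at most $\epsilon$. The components of this graph are the *clusters*. A non-core point belongs to each cluster that has a core point within distance $\epsilon$ of it.

**Two Related Problems.** The *sign problem* takes $n$ red and blue vectors in $\mathbb Z^7$. It asks for a red $p$ and a blue $h$ with $\langle p,h\rangle<0$, if there are any. In homogeneous coordinates, this includes offline halfspace emptiness in six dimensions. *Hopcroft's problem* takes $n$ points and $n$ lines in the plane and asks whether some point lies on some line.

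**Computational Model.** We use the work-depth model with concurrent writes. Coordinates are integers of absolute value at most $U$, and words have $O(\log(nU))$ bits.

**Tools.** We use the following results.

- **(T1)** For a range space of bounded VC-dimension and any probability measure, some set of $O(r\log r)$ elements meets every range of measure greater than $1/r$ [16].
- **(T2)** A polytope of dimension at most five with $t$ facets can be partitioned into $O(t^2)$ relatively open simplices. This follows from the Upper Bound Theorem and the bottom-vertex triangulation [9].
- **(T3)** Let a finite measure on $\mathbb R^m$ vanish on algebraic hypersurfaces. For every $j$ there are $j$ polynomials, with total degree $O(2^{j/m})$, whose $2^j$ strict sign classes have equal measure [15].
- **(T4)** Let $\Gamma$ be a complex variety of dimension $k$ and bounded degree. Removing the zeros of a polynomial of degree $D$ from the real points of $\Gamma$ leaves $O(D^k)$ connected components [4, 21].
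- **(T5)** For weighted set cover on $u$ elements, the greedy cover costs at most $1+\ln u$ times any fractional cover [8].

We also use disintegration of measures, Lusin's theorem, measurable selection, and the theorem on dimensions of fibers of algebraic maps.

## 3 DBSCAN Algorithm Overview

We follow the grid framework of [14, 22] and replace its connectivity test. We may assume that $\epsilon^2$ is an integer and that $\epsilon=O(U)$.

Place the points in cells of side $\max(1,\lfloor\epsilon/3\rfloor)$. Points in the same cell are within distance $\epsilon$, and each cell has $O(1)$ neighbors that can contain a point within distance $\epsilon$ of it. Sorting [10] builds the cells and finds their neighbors. Marking core points and assigning non-core points take $O(n\cdot\mathsf{minPts})$ work and $O(\log n)$ depth, as in [22].

It remains to test, for each pair of neighboring cells, whether they contain core points $x,y$ with $|x-y|\le\epsilon$. In five dimensions this is a sign problem, because

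$$\big\langle (x,\,|x|^2,\,1),\ (-4y,\,2,\,2|y|^2-2\epsilon^2-1)\big\rangle=2(|x-y|^2-\epsilon^2)-1 .$$

Each point takes part in $O(1)$ tests. A connectivity computation [20] on the resulting graph of cells gives the clusters in $O(n\log n)$ work and $O(\log n)$ depth.

## 4 Algorithm for the Sign Problem

Fix rational constants $\alpha>4/3$ and $0<\eta\le1$. A *block* consists of nonempty sets $X$ of red vectors and $Y$ of blue vectors, with a bound $M$ on $|\langle p,h\rangle|$ over $X\times Y$. Its *potential* is

$$\Phi=(|X|+|Y|)^\alpha M^\eta .$$

The input is a block with $M=7U^2$. A block with $M<1$ has only zero products and is discarded.

### 4.1 Normalization

Choose $p_1,\dots,p_s\in X$ greedily, each farthest from the span of its predecessors, until they span $X$. In the Gram–Schmidt basis, the $i$-th coordinate of any $p\in X$ is at most that of $p_i$ in absolute value. Back substitution therefore gives $p=\sum_i\lambda_ip_i$ with $|\lambda_i|\le2^7$. Put

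$$\hat p=(\lambda_1,\dots,\lambda_s,0,\dots,0),\qquad \hat h=\tfrac1M\big(\langle p_1,h\rangle,\dots,\langle p_s,h\rangle,0,\dots,0\big).$$

Both vectors lie in the cube $[-2^7,2^7]^7$, and $\langle\hat p,\hat h\rangle=\langle p,h\rangle/M$.

### 4.2 Covering the Undecided Pairs

For an integer $K$, round these vectors to the grid of mesh $1/K$. Each product changes by at most $e_K=2^{10}/K$. The result is a *grid configuration*: red and blue sets of grid points in the cube, carrying measures $\mu$ and $\nu$ of combined mass one. The mass of a grid point is the fraction of the block's vectors that round to it and have its color.

A red–blue pair of grid points is *negative* if its product is below $-e_K$. It is *undecided* if its product lies in $[-e_K,e_K]$. A negative pair solves the problem. Otherwise every solution rounds to an undecided pair.

For sets $A$ and $B$ of vectors, write

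$$\operatorname{ht}(A,B)=\sup_{a\in A,\ b\in B}|\langle a,b\rangle| .$$

A *rectangle* is a product $A\times B$ of a red set and a blue set. In a grid configuration, its *cost* is

$$w(A\times B)=(\mu(A)+\nu(B))^\alpha\,(\operatorname{ht}(A,B)+e_K)^\eta .$$

The vectors that round into $A$ and $B$ form a block with bound $M(\operatorname{ht}(A,B)+e_K)$. Its potential is $w(A\times B)\,\Phi$.

A *fractional cover* gives nonnegative weights to rectangles so that each undecided pair receives total weight at least one. Section 5 proves the following lemma.

**Lemma 1 (Covering).** *There is a constant $K=K(\alpha,\eta)$ such that every grid configuration without a negative pair has a fractional cover of cost at most $1/4$.*

Finding the cover is a linear program of constant size. Evaluating costs within a factor of two, we find a cover of cost at most $1/2$. The algorithm does not need to know $K$, since it can try $K=1,2,\dots$ in turn.

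### 4.3 Rounding the Cover

Apply Sections 4.1 and 4.2 recursively for $j$ levels. Give each leaf the product of the weights on its path. Unless a solution has been found, each solution pair lies in leaves of total weight at least one. The weighted sum of the leaf potentials is at most $2^{-j}\Phi$.

Say that two vectors of one color have the same *type* if they belong to the same leaves. The tree has $2^{O(j)}$ nodes. Membership in a node is decided by comparing linear functions of the vector with grid thresholds at its ancestors. So the types are determined by an arrangement of $2^{O(j)}$ hyperplanes in $\mathbb R^7$, and there are $2^{O(j)}$ pairs of types.

Apply (T5) to the pairs of types that receive weight at least one. This selects leaves that contain every solution and have total potential $O(j)2^{-j}\Phi$. For a suitable constant $j$, this is at most $\Phi/2$.

The algorithm recurses on the selected leaves in parallel. One such step takes $O(|X|+|Y|)$ work and $O(\log n)$ depth.

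## 5 Analysis

We show that failure of Lemma 1 produces a limiting object (Section 5.1), and that no such object exists (Sections 5.2–5.4).

### 5.1 Passing to a Limit

A *system* consists of compact sets $P,H\subset\mathbb R^7$, finite Borel measures $\mu$ on $P$ and $\nu$ on $H$, and a nonzero finite Borel measure $\sigma$ on $P\times H$. Each of $P$ and $H$ must lie in an affine hyperplane that avoids the origin. We also require three conditions.

- **(S1)** $\langle p,h\rangle\ge0$ on $P\times H$, with equality $\sigma$-almost everywhere.
- **(S2)** For some constant $C$ and all Borel sets $X,Y$,
$$\sigma(X\times Y)\le C(\mu(X)+\nu(Y))^\alpha\operatorname{ht}(X,Y)^\eta .$$
- **(S3)** The marginals $\sigma_1,\sigma_2$ of $\sigma$ have the same null sets as $\mu,\nu$, respectively.

The definition is symmetric in the two colors. By (S2), rectangles of height zero are null. Applying this to $\{p\}\times p^\perp$ and $h^\perp\times\{h\}$ shows that $\mu$ and $\nu$ have no atoms.

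We may restrict $\sigma$ to any Borel set of positive measure, and then restrict $\mu,\nu$ to the sets where the new marginals have positive density. This gives another system, which we call a *restriction*.

We write $\sigma_h$ for the conditional probability measure on $P$ given $h$. For almost every $h$, its support lies in $h^\perp$.

**Lemma 2.** *If Lemma 1 is false, then a system exists.*

*Proof.* For each $K$, take a counterexample $(P_K,H_K,\mu_K,\nu_K)$. Linear programming duality gives a measure $\sigma_K$ of mass $1/4$ on its undecided pairs, with $\sigma_K(A\times B)\le w(A\times B)$ for all rectangles.

Pass to a subsequence on which the sets converge in Hausdorff distance and the measures converge weakly. The limits satisfy (S1), and $\sigma$ has mass $1/4$.

Let $X\subset P$ and $Y\subset H$ be compact, with open $s$-neighborhoods $X^s$ and $Y^s$. Then

$$\sigma(X\times Y)\le\liminf_K\sigma_K(X^s\times Y^s)\le\big(\mu(\overline{X^s})+\nu(\overline{Y^s})\big)^\alpha\operatorname{ht}(X^s,Y^s)^\eta .$$

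Letting $s\to0$ gives (S2) for compact sets. Inner regularity extends it to Borel sets.

The sets $\{0\}\times H$ and $P\times\{0\}$ have height zero. Hence there is a compact rectangle of positive measure on which one coordinate of $p$ and one coordinate of $h$ have fixed signs and are bounded away from zero. Restrict to it, and divide each vector by the absolute value of that coordinate. This puts $P$ and $H$ in affine hyperplanes and changes heights by a bounded factor.

Finally, add the marginals of $\sigma$ to $\mu$ and $\nu$, which preserves (S2). Restrict $\mu,\nu$ to where the marginals have positive density, which gives (S3). ∎

### 5.2 Contacts Lie in Small Subspaces

The measure $\sigma_h$ lies in $h^\perp$, which has dimension six. The next lemma saves two more dimensions.

**Lemma 3.** *In every system, for a set of $h$ of positive $\sigma_2$-measure, some linear subspace of dimension at most four has positive $\sigma_h$-measure.*

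*Proof.* Suppose instead that almost every $\sigma_h$ vanishes on all subspaces of dimension at most four. Let $w_0$ satisfy $\langle w_0,h\rangle=1$ on $H$.

**Step 1: The blue vectors lie on a curve.** By Lusin's theorem, there is a compact $T\subset H$ with $\sigma_2(T)>0$ on which $h\mapsto\sigma_h$ is weakly continuous. We may assume that the almost-everywhere properties above hold throughout $T$. Weak continuity and compactness give, for each $h\in T$,

$$\sup_{p\in\operatorname{supp}\sigma_h}\operatorname{dist}(p,\operatorname{supp}\sigma_{h'})\to0\quad\text{as }h'\to h\text{ in }T. \tag{1}$$

Choose $h_0$ in the support of $\sigma_2|_T$ and independent vectors $a_1,\dots,a_5\in\operatorname{supp}\sigma_{h_0}$. Choose $w_1$ so that $a_1,\dots,a_5,w_0,w_1$ is a basis.

Fix a small $s>0$. If $h,h'\in T$ are close to $h_0$, then (1) gives $q_i\in\operatorname{supp}\sigma_h$ and $q_i'\in\operatorname{supp}\sigma_{h'}$ within distance $s$ of $a_i$. By (S1),

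$$\langle q_i,h'-h\rangle\ge0\ge\langle q_i',h'-h\rangle .$$

Thus $|\langle a_i,h'-h\rangle|\le s|h'-h|$. Also $\langle w_0,h'-h\rangle=0$. For small $s$, it follows that $|h'-h|\le L|\langle w_1,h'-h\rangle|$ for a constant $L$.

Shrink $T$ to a closed ball around $h_0$ where this holds, and restrict $\sigma$ to $P\times T$. After rescaling $w_1$ and adding a multiple of $w_0$, the parameter $t=\langle w_1,h\rangle$ lies in $[0,1)$. We identify $T$ with its set of parameters and write $h(t)$ for the resulting $L$-Lipschitz map.

For an interval $I$, let $\Omega(I)$ be the supremum of $|h(t)-\bar h|$ over all $t^-\le t\le t^+$ in $T\cap I$. Here $\bar h$ is the point with parameter $t$ on the segment from $h(t^-)$ to $h(t^+)$. We will use the following fact:

$$\text{if }h(T\cap I)\text{ lies within distance }\omega\text{ of a line, then }\Omega(I)=O(\omega). \tag{2}$$

To see this, let $u$ be a unit direction of the line. All vectors $h(t)-\bar h$ and $h(t)-h(t')$ have the form $\lambda u+O(\omega)$. If $|\langle w_1,u\rangle|\ge1/(2L)$, then $\langle w_1,h(t)-\bar h\rangle=0$ forces $\lambda=O(\omega)$. Otherwise the Lipschitz bound forces $h(T\cap I)$ to have diameter $O(\omega)$.

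**Step 2: Zeros occur on both sides at many scales.** Put $\gamma=\eta/4$ and fix an integer $b\ge8^{1/\gamma}$. Let $I_j(t)$ be the $b$-adic interval of length $b^{-j}$ containing $t$. An interval is *occupied* for $p$ if it contains some $t\in T$ with $\langle p,h(t)\rangle=0$.

Call level $j$ *central* for $(p,t)$ if $I_j(t)$ has an occupied child at least two places to the left of $I_{j+1}(t)$, and another at least two places to the right. We claim:

$$\text{for }\sigma\text{-almost every }(p,t)\text{ and all large }N,\text{ more than }\gamma N\text{ levels below }N\text{ are central.} \tag{3}$$

Fix $p$. In any interval, at most four occupied children fail to be central. So the number of occupied intervals of length $b^{-N}$ with at most $\gamma N$ central levels is at most

$$2^N\,4^N\,b^{\gamma N}\le b^{2\gamma N}.$$

For an interval $I$ of this length, let $X_I$ be the set of $p$ for which $I$ is one of these intervals, and let $Y_I=h(T\cap I)$. Each $p\in X_I$ vanishes somewhere on $Y_I$, so $\operatorname{ht}(X_I,Y_I)=O(b^{-N})$. Moreover,

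$$\sum_I\big(\mu(X_I)+\nu(Y_I)\big)=O(b^{2\gamma N}).$$

Since $\alpha\ge1$, (S2) bounds the total measure of these rectangles by $O(b^{-\eta N/2})$. The Borel–Cantelli lemma gives (3).

**Step 3: The curve is flatter than any power.** Call level $j$ *rich* for $t$ if it is central for a set of $p$ of $\sigma_{h(t)}$-measure at least $\gamma/2$. By (3) and Fatou's lemma, for almost every $t$ and all large $N$, at least $\gamma N/3$ levels below $N$ are rich. Fix such a $t$.

The measure $\sigma_{h(t)}$ vanishes on subspaces of dimension at most four. By compactness, for some $c>0$ the $c$-neighborhood of every such subspace has measure less than $\gamma/2$. So at each rich level $j$ we can choose $p_1,\dots,p_5\in\operatorname{supp}\sigma_{h(t)}$ for which $j$ is central, each at distance at least $c$ from the span of its predecessors.

Let $t'\in T\cap I_{j+1}(t)$. By centrality, $p_i$ vanishes at points $h(t^-)$ and $h(t^+)$ with $t^-<t'<t^+$ in $I_j(t)$. It therefore vanishes at the point $\bar h$ with parameter $t'$ on their chord, and $|h(t')-\bar h|\le\Omega(I_j(t))$.

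By (1), there is $q\in\operatorname{supp}\sigma_{h(t')}$ with $|q-p_i|\le s_j$, where $s_j\to0$ depends only on $t$ and $j$. We have $\langle q,h(t')\rangle=0$ and $\langle q,\bar h\rangle\ge0$. Hence

$$0\le\langle p_i,h(t')\rangle=\langle p_i,h(t')-\bar h\rangle\le\langle p_i-q,\ h(t')-\bar h\rangle\le s_j\,\Omega(I_j(t)).$$

Consider the line defined by $\langle p_i,x\rangle=0$ for $i\le5$ and $\langle w_0,x\rangle=1$. These six equations are independent, with a bound depending only on $t$. Thus $h(T\cap I_{j+1}(t))$ lies within $O(s_j\Omega(I_j(t)))$ of the line. By (2), at every rich level,

$$\Omega(I_{j+1}(t))\le C_t\,s_j\,\Omega(I_j(t)).$$

At other levels $\Omega$ does not increase. Since $s_j\to0$ and rich levels have positive lower density, for every fixed $A$ we obtain

$$\Omega(I_N(t))\le b^{-AN}\quad\text{for all large }N. \tag{4}$$

**Step 4: A contradiction.** Put $A=2/\gamma+2/\eta$ and $\rho=b^{-N}$. Let $G_N$ be the set of $(p,t)$ such that $\Omega(I_N(t))\le\rho^A$ and some level $j$ with $N\le j<\lceil N/\gamma\rceil$ is central. By (3) and (4), $\sigma(G_N)\to\sigma(P\times T)>0$.

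For $(p,t)\in G_N$, the vector $p$ vanishes at two parameters $t^-,t^+\in I_N(t)$ that are at least $\rho^{2/\gamma}$ apart. Let $t'\in T\cap I_N(t)$. Among the three points with parameters $t^-,t^+,t'$, the middle one lies within $\rho^A$ of the chord of the others. Interpolating or extrapolating gives

$$|\langle p,h(t')\rangle|=O(\rho^{A-2/\gamma})=O(\rho^{2/\eta}).$$

So $G_N$ is covered by $1/\rho$ rectangles of height $O(\rho^{2/\eta})$, one for each interval. By (S2), $\sigma(G_N)=O(\rho)\to0$, a contradiction. ∎

### 5.3 Partitioning a System

Call a system *red-thin* if the following holds for all $r\ge2$ and all Borel sets $X,Y$. Up to a $\sigma$-null set, $X\times Y$ is covered by $O(r^2\log^2r)$ rectangles $X'\times Y'$ with

$$\mu(X')\le\mu(X)/r^2,\qquad\nu(Y')\le\nu(Y)/r .$$

The implied constant may depend on the system, but not on $r$, $X$ or $Y$. Define *blue-thin* by exchanging the colors. Both properties pass to restrictions.

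**Lemma 4.** *If a linear hyperplane has positive $\sigma_1$-measure, then some restriction is red-thin.*

*Proof.* Restrict to the hyperplane. The red vectors now lie in an affine space of dimension at most five. Say that $h$ *crosses* a relatively open simplex if it takes both signs there.

By (T1), there are $O(r\log r)$ vectors in $Y$ such that any simplex crossed by none of them is crossed by measure at most $\nu(Y)/r$. Intersect their nonnegative halfspaces with a bounding simplex. By (S1), this polytope contains the red vectors. By (T2), it splits into $O(r^2\log^2r)$ open simplices, none crossed by a chosen vector.

If $h$ vanishes at a point of such a simplex $\Delta$ without crossing it, then $h$ vanishes on all of $\Delta$. These pairs form a rectangle of height zero, which is null. For the other pairs, use the rectangle formed by $X\cap\Delta$ and the vectors of $Y$ that cross $\Delta$.

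Finally, split the red sides into pieces of measure at most $\mu(X)/r^2$. This adds at most $r^2$ rectangles. ∎

**Lemma 5.** *Let $\varphi:P\to\mathbb R^m$ be a Borel map, with $m\ge1$, such that $\varphi_*\mu$ vanishes on algebraic hypersurfaces. Suppose that for almost every $h$, the measure $\varphi_*\sigma_h$ is carried by a complex variety of dimension at most $m/2$ and uniformly bounded degree. Then the system is red-thin.*

*Proof.* By (T3), polynomials of total degree $D=O(r^{2/m})$ split $X$, up to a null set, into $O(r^2)$ classes $X_i$ of measure at most $\mu(X)/r^2$. Let $Y_i=\{h\in Y:\sigma_h(X_i)>0\}$.

By (T4), almost every $h$ belongs to $O(D^{m/2})=O(r)$ of the sets $Y_i$. Hence $\sum_i\nu(Y_i)=O(r)\nu(Y)$. Splitting each $Y_i$ into pieces of measure at most $\nu(Y)/r$ gives $O(r^2)$ rectangles. ∎

**Lemma 6.** *Every system has a red-thin restriction.*

*Proof.* By Lemma 4, we may assume that $\sigma_1$ vanishes on linear hyperplanes. We view red vectors as points of projective space $\mathbb P^6$. All dimensions in this proof are projective dimensions over $\mathbb C$.

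**The incidence variety.** Let $l$ be least such that, for a positive-measure set of $h$, some real $l$-plane has positive $\sigma_h$-measure. Lemma 3 gives $l\le3$. Choose such a plane $\Lambda_h$ measurably, and restrict $\sigma$ to $p\in\Lambda_h$. By minimality, almost every $\sigma_h$ vanishes on proper subspaces of $\Lambda_h$.

Consider the distribution of $(p,\Lambda_h)$ in the product of $\mathbb P^6$ and the Grassmannian. Choose an irreducible variety $\mathcal Z$ of least dimension that has positive measure, and restrict to it. Proper subvarieties of $\mathcal Z$ are now null. Its real points are Zariski dense, so it is defined over $\mathbb R$.

Let $V$ and $\mathcal W$ be the two projections of $\mathcal Z$, with dimensions $m$ and $f$. The variety $V$ spans $\mathbb P^6$, so $m,f\ge1$. For general $\Lambda\in\mathcal W$, the fiber $S_\Lambda\subset\Lambda\cap V$ has pure dimension $k\le l$. We have $k<m$, since otherwise $V\subset\Lambda$.

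Every component of a general $S_\Lambda$ spans $\Lambda$. Indeed, the dimension of the span of the component through $x$ is constant on a dense open set of pairs $(x,\Lambda)\in\mathcal Z$. For almost every $(p,h)$, the component through $p$ has positive $\sigma_h$-measure, so that dimension is $l$. In particular, distinct general fibers have no common component.

**A criterion.** Call a real rational map $\psi$ on $\mathcal Z$ *good* if:

- it takes finitely many values on a general fiber over $V$;
- its image has dimension $m'\ge1$; and
- the image of a general fiber over $\mathcal W$ has dimension at most $m'/2$.

A good map yields a red-thin restriction, as follows. Keep $m'$ algebraically independent affine coordinates of $\psi$. For almost every $p$, the value $\psi(p,\Lambda_h)$ belongs to a set of bounded size that depends only on $p$. Order these sets lexicographically and restrict $\sigma$ to one index. Then $\psi(p,\Lambda_h)=\varphi(p)$ for a Borel map $\varphi$.

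Preimages of hypersurfaces are null, because they lie in proper subvarieties of $\mathcal Z$. The images of the fibers form an algebraic family, so their degrees are bounded. Lemma 5 applies.

We use two facts to find a good map.

*Fact A. Suppose that an irreducible family of dimension $f\ge2$ sweeps out an irreducible variety of dimension $k+1$. Suppose its general members have pure dimension $k$, and distinct ones have no common component. Then two general members meet in dimension at least $k-1$.*

The members through a general point form a family of dimension $f-1\ge1$. So triples consisting of a point and two distinct members through it form a set of dimension $(k+1)+2(f-1)=2f+k-1$. Project this set to the pairs of members, which form an irreducible variety of dimension $2f$. The fibers have dimension at most $k-1$. Hence the image is dense, and its general fiber has dimension $k-1$.

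*Fact B. If two general planes of $\mathcal W$ meet in dimension at least $l-2$, then a good map exists.*

The condition is closed, so it holds for all pairs. Fix a real $\Lambda_0\in\mathcal W$ and project $\mathbb P^6$ from it onto $\mathbb P^{5-l}$, where $5-l\ge2$. Each $\Lambda$ maps into a line, and the image of $V$ spans the target. If that image has dimension at least two, the projection is good. Otherwise it is an irreducible curve that is not a line. Each $S_\Lambda$ then has a finite image, and the projection is again good.

**The cases.** If $m\ge2k$, then $\psi(x,\Lambda)=x$ is good. Otherwise $(k,m)$ is $(2,3)$, $(3,4)$ or $(3,5)$.

Suppose $m=k+1$. If $f=1$, the general fiber of $\mathcal Z$ over $V$ is finite, so $\psi(x,\Lambda)=\Lambda$ is good. If $f\ge2$, Fact A shows that two general planes meet in dimension at least $k-1\ge l-2$. Fact B applies.

It remains to treat $(k,m)=(3,5)$. Here $S_\Lambda=\Lambda$, the variety $V$ is a hypersurface, and $f\ge2$. Let $g$ send a smooth point of $V$ to its tangent hyperplane, viewed as a point of the dual space. Let $V^*$ be the closure of its image, of dimension $m^*$.

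The tangent hyperplane at a point of $\Lambda$ contains $\Lambda$. So $g(\Lambda)$ lies in $\Lambda^\perp$, the two-dimensional space of hyperplanes containing $\Lambda$. Let $k^*\le2$ be the dimension of $g(\Lambda)$ for general $\Lambda$.

We have $k^*<m^*$. Otherwise $V^*\subset\Lambda^\perp$ for every general $\Lambda$, and one hyperplane would contain all of $V$. If $m^*\ge2k^*$, then $g$ is good.

The only remaining possibility is $(k^*,m^*)=(2,3)$. Then the planes $\Lambda^\perp$ sweep out the threefold $V^*$, and by Fact A two general ones meet in a line. This says that $\Lambda$ and $\Lambda'$ span a $4$-plane, so they meet in dimension two. Fact B applies. ∎

### 5.4 Work and Depth

*Proof of Lemma 1.* If the lemma is false, Lemma 2 gives a system. Apply Lemma 6, and then apply it again with the colors exchanged. The resulting restriction is both red-thin and blue-thin.

Cover $P\times H$ using the first property, and cover each resulting rectangle using the second. This gives $O(r^4\log^4r)$ rectangles whose two sides both have measure $O(r^{-3})$. By (S2),

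$$\sigma(P\times H)=O(r^{4-3\alpha}\log^4r).$$

Since $\alpha>4/3$, this tends to zero as $r\to\infty$. That contradicts $\sigma\ne0$. ∎

Each step of Section 4.3 takes $O(|X|+|Y|)=O(\Phi)$ work, and the total potential halves from one level of recursion to the next. The total work is therefore $O(n^\alpha U^{2\eta})$. Every retained block has potential at least one, so there are $O(\log(nU))$ levels. All computations use the original vectors and bounds $M$ of $O(\log(nU))$ bits. Choosing $\alpha$ close to $4/3$ and $\eta$ small gives the following theorem.

**Theorem 1.** *For every $\delta>0$, the sign problem, and hence offline halfspace emptiness in six dimensions, can be solved deterministically in $O(n^{4/3+\delta}U^\delta)$ work and $O(\log n\log(nU))$ depth.*

The sign problems in Section 3 have total size $O(n)$ and entries of size $O(U^2)$, so their combined work obeys the same bound. BCP follows by binary search on the squared distance. Diameter follows in the same way after negating the blue vectors. The EMST reduces to BCP on subsets of the input with polylogarithmic overhead [1].

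**Theorem 2.** *Let $\delta>0$, and consider $n$ points in at most five dimensions with integer coordinates bounded by $U$. Exact DBSCAN can be computed deterministically in $O(n^{4/3+\delta}U^\delta+n\cdot\mathsf{minPts})$ work and $O(\log n\log(nU))$ depth. BCP, diameter and EMST can be computed deterministically in $O(n^{4/3+\delta}U^\delta)$ time.*

## 6 Hardness in Four Dimensions

The known reduction expands $(y-ax-b)^2$ into four products of a point term and a line term, plus terms depending on only one of them. It spends one coordinate on each product and one more on the remaining terms. We obtain the product $a^2x^2$ from the curvature of the unit sphere, which saves a coordinate.

Consider points and lines with integer coordinates and coefficients bounded by $W$. Vertical lines can be handled by sorting. Write the others as $y=ax+b$, and divide $x,a$ by $W$ and $y,b$ by $W^2$. All four quantities now lie in $[-1,1]$. Every nonzero value of $|y-ax-b|$ is at least $g=W^{-3}$.

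For $0<\tau\le1$, map the point $(x,y)$ and the line $(a,b)$ to

$$\begin{aligned}
p&=\big(2\tau x,\ \ 2\tau^2y,\ \ 4\tau^3xy,\ \ 2\tau^2x^2+2\tau^4(x^4-y^2)\big),\\
q&=\big(-4\tau^3ab,\ \ 4\tau^2b,\ \ 2\tau a,\ \ 1-2\tau^2a^2-2\tau^4(a^4+2b^2)\big).
\end{aligned}$$

Up to $O(\tau^6)$, the four squared coordinate differences are

$$\begin{aligned}
&4\tau^2x^2+16\tau^4abx,\\
&4\tau^4(y-2b)^2,\\
&4\tau^2a^2-16\tau^4axy,\\
&1-4\tau^2(a^2+x^2)+4\tau^4(2a^2x^2+y^2-2b^2).
\end{aligned}$$

Adding them gives

$$|p-q|^2=1+8\tau^4(y-ax-b)^2+O(\tau^6),$$

with an absolute implied constant.

Take $\tau=g/C$ for a large integer constant $C$, and round all coordinates to multiples of $\tau^6$. The total error in a squared distance is less than $\tau^4g^2$. With $\epsilon^2=1+4\tau^4g^2$, we have $|p-q|\le\epsilon$ exactly when the point lies on the line. Scaling by $\tau^{-6}$ gives integer coordinates of size $W^{O(1)}$.

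Before scaling, the images of the points lie within $O(\tau)$ of the origin, and the images of the lines lie within $O(\tau)$ of $(0,0,0,1)$. Duplicating inputs if necessary, each group has at least $\mathsf{minPts}$ members, so all images are core points. DBSCAN returns one cluster if there is an incidence, and two otherwise. The BCP of the two groups also decides the instance, and it is the only EMST edge between them.

**Theorem 3.** *Hopcroft's problem with integer inputs bounded by $W$ reduces in $O(n\log n)$ work to one instance of four-dimensional DBSCAN with $O(n)$ points, any fixed $\mathsf{minPts}$, and integer coordinates bounded by $W^{O(1)}$. The same holds for BCP and EMST.*

Together, Theorems 2 and 3 give the claimed exponent.

**Corollary 4.** *Suppose that for no $\delta>0$ can Hopcroft's problem on polynomially bounded integers be solved in $O(n^{4/3-\delta})$ time. Then, on polynomially bounded integers, the optimal exponent for BCP, EMST and exact DBSCAN with constant $\mathsf{minPts}$ is $4/3$ in both four and five dimensions.*

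## 7 Related Work

The earlier upper bounds rest on the worst-case complexity of intersections of halfspaces, through nearest neighbor structures [1, 9] or shallow cuttings [18]. That complexity is cubic in six dimensions, which gives the exponent $3/2$. Lemma 4 is the classical argument in five dimensions, where the complexity is quadratic.

Erickson [11] introduced the squaring reduction from Hopcroft's problem that Section 6 refines. He also proved an $\Omega(n^{4/3})$ lower bound for Hopcroft's problem for partitioning algorithms [12]. Chan and Har-Peled [6] study related incidence bounds for halfspaces and unit balls, and note the $n^{4/3}$ construction for unit balls in five dimensions.

Several ideas in the proof come from other areas. Lemma 2 follows the duality proof of Frostman's lemma [19]. Step 1 of Lemma 3 is a form of the theorem that points of a convex body with large normal cones lie on Lipschitz surfaces [2, 23]. Section 5.3 uses polynomial partitioning as in [15, 21], together with classical arguments about families of linear spaces and the Gauss map. The normalization in Section 4.1 is a barycentric spanner [3]. The fourth-order term used in Section 6 is of the kind measured by the Ma–Trudinger–Wang tensor in optimal transport [17].

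## 8 Conclusion

For polynomially bounded integer coordinates, exact DBSCAN in five dimensions takes $O(n^{4/3+\delta})$ work and polylogarithmic depth. A smaller exponent, even in four dimensions, would give a faster algorithm for Hopcroft's problem. The same exponent is therefore the right target for BCP and EMST in these dimensions. Two questions remain: whether the dependence on $U$ can be removed, and whether the exponent $4/3$ extends to DBSCAN in six dimensions.
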